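\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\dv}{\dot\partial}
\newcommand{\Tt}{\widetilde T}

\begin{document}

\begin{center}
{\Large\bf K\"AHLER-FINSLER METRICS OF\\[4pt] CONSTANT HOLOMORPHIC CURVATURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
{\small
\begin{quote}{\sc Abstract.} We prove that every K\"ahler-Finsler metric of constant nonzero holomorphic curvature is hermitian. This settles the negative case of the space form problem studied by Abate and Patrizio, with no assumption of completeness, convexity, or symmetry of the curvature. We also obtain an explicit formula for the bisectional curvature of the Kobayashi metric of a strongly convex domain. This curvature is always negative, and the metric is K\"ahler only if the domain is biholomorphic to the ball.
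\end{quote}}

\bigskip
\section{Introduction}

In \cite{AP3} Abate and Patrizio addressed the problem of extending to Finsler metrics the classification of K\"ahler manifolds of constant holomorphic curvature. They worked under a symmetry assumption on the curvature, which is condition \eqref{eq:S} below. Adding suitable hypotheses of completeness and convexity, they identified the simply connected models of positive and zero curvature with $\mathbb P^n$ and $\Com^n$. In negative curvature they obtained a Cartan-Hadamard theorem, but no classification. Related results are due to Bland and Kalka \cite{BK}.

The negative case has a large supply of natural candidates, provided by the following result of Lempert \cite{Le1,Le2} (see \cite[Chapter 3]{AP1} for its formulation in the language of Finsler geometry).

\begin{thm}\label{thm:Lempert}
Let $D\subset\Com^n$ be a bounded strongly convex domain with $C^\infty$ boundary. The Kobayashi metric of $D$ is a complete, strongly convex, weakly K\"ahler Finsler metric, of constant holomorphic curvature $-4$.
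\end{thm}

Two questions arise. Are these metrics K\"ahler, rather than just weakly K\"ahler? More generally, is there a K\"ahler-Finsler metric of constant negative holomorphic curvature which is not hermitian? As far as we know, the second question has been answered only within special families, such as Randers metrics \cite{CS2} and unitary invariant metrics \cite{Zh}. Even the existence of weakly K\"ahler metrics that are not K\"ahler was an open problem until the examples of \cite{CGZ}.

We answer both questions. In section \ref{sec:class} we prove that {\em a K\"ahler-Finsler metric of constant nonzero holomorphic curvature is hermitian} (Theorem \ref{thm:main}). The statement is local, and needs neither convexity nor condition \eqref{eq:S}. We also treat curvature zero without assuming \eqref{eq:S}, but in that case we do require convexity. In section \ref{sec:Kob} we deduce that {\em if the Kobayashi metric of a strongly convex domain is K\"ahler over some nonempty open subset, then the domain is biholomorphic to the ball.}

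The proof goes as follows. After collecting some identities in section \ref{sec:id}, we show in section \ref{sec:weak} that, for a weakly K\"ahler metric of constant holomorphic curvature, condition \eqref{eq:S} holds automatically wherever the metric is not too far from being convex. There the bisectional curvature is determined by the Hessian of the metric along the fibres. As a by-product, the Kobayashi metrics of Theorem \ref{thm:Lempert} have negative bisectional curvature. In section \ref{sec:van} we show that on the same open set the K\"ahler condition forces the $(2,0)$ part of the Hessian to vanish. A connectedness argument concludes the proof.

The method of differentiating the curvature condition along the fibres goes back to \cite{AP3,BK}, and so does the sign argument that deals with positive curvature. The steps which remove the symmetry assumption and handle negative curvature are Lemma \ref{lemma:sym} and Proposition \ref{prop:van}.

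\smallskip
We end this introduction by fixing definitions and notation, for which the reference is \cite{AP1}. Let $X$ be a connected complex manifold of dimension $n\ge 2$ (in dimension one every Finsler metric is hermitian), and let $\pi\colon\Tt\to X$ be its holomorphic tangent bundle with the zero section removed. Local coordinates $z^i$ on $X$ induce coordinates $(z^i,v^i)$ on $\Tt$; we write $\partial_i=\partial/\partial z^i$ and $\dv_i=\partial/\partial v^i$, and sum over repeated indices. A function $f$ has bidegree $(p,q)$ if $f(z,\lambda v)=\lambda^p\bar\lambda^qf(z,v)$ for all $\lambda\in\Com^\ast$.

\begin{defin}
A Finsler metric on $X$ is a positive $C^\infty$ function $G$ on $\Tt$, of bidegree $(1,1)$, such that the matrix $G_{i\bar j}=\dv_i\dv_{\bar j}G$ is positive definite. It is convex (respectively, strongly convex) if the real Hessian of $G$ along the fibres is positive semidefinite (respectively, definite). It is hermitian if $G_{i\bar j}$ does not depend on $v$.
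\end{defin}

Thus $G$ is the square of the length function. Subscripts of $G$ denote derivatives with respect to $v$ and $\bar v$, or with respect to $z$ and $\bar z$ if they follow a semicolon. Let $G^{\bar ji}$ be the inverse of $G_{i\bar j}$, and set
\[
N^i_k=G^{\bar ji}G_{\bar j;k},\qquad S^i=N^i_kv^k,\qquad
\delta_k=\partial_k-N^i_k\dv_i,\qquad \chi=v^k\delta_k=v^k\partial_k-S^i\dv_i .
\]
The conjugate vector fields are denoted by $\delta_{\bar k}$ and $\bar\chi$. Since $N^i_k$ has bidegree $(1,0)$, the horizontal torsion of the Chern-Finsler connection, contracted with $v$, is
\[
\theta^i_k=v^j(\dv_kN^i_j-\dv_jN^i_k)=\dv_kS^i-2N^i_k .
\]

\begin{defin}
The metric $G$ is K\"ahler if $\theta^i_k=0$, and is weakly K\"ahler if $G_i\theta^i_k=0$.
\end{defin}

For hermitian metrics both notions reduce to the usual one. The notion of strongly K\"ahler metric used in \cite{AP1} is equivalent to that of K\"ahler metric \cite{CS1}. The curvature is given by
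\[
R^i_{k\bar l}=-\delta_{\bar l}N^i_k,\qquad R_{k\bar l}=G_iR^i_{k\bar l}.
\]

\begin{defin}
For nonzero vectors $v,w$ at the same point, the holomorphic bisectional curvature is
\[
B(v,w)=\frac{2R_{k\bar l}(v)\,w^k\bar w^l}{G(v)\,G_{k\bar l}(v)\,w^k\bar w^l},
\]
and the holomorphic curvature is $B(v,v)$.
\end{defin}

So the holomorphic curvature is the constant $2c$ when $R_{k\bar l}v^k\bar v^l=cG^2$. In this notation, the symmetry condition of Abate and Patrizio reads
\begin{equation}\label{eq:S}
R_{k\bar l}\,\bar v^l=v^m\bar v^l\,\dv_kR_{m\bar l}.
\end{equation}

\bigskip
\section{Identities for the curvature}\label{sec:id}

All computations take place in a coordinate chart. We shall use without comment the Euler identities
\[
G_iv^i=G,\qquad G_{i\bar j}v^i=G_{\bar j},\qquad G^{\bar ji}G_{\bar j}=v^i,\qquad G_{ij}v^j=0 .
\]
From the definition of $N^i_k$ one gets
\begin{equation}\label{eq:basic}
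\delta_kG_{\bar j}=0,\qquad \delta_{\bar k}G_j=0,\qquad G_iN^i_k=G_{;k},\qquad \delta_kG=\delta_{\bar k}G=0 .
\end{equation}
The definitions also give the commutation rules
\begin{align}
[\delta_{\bar l},\delta_k]&=R^i_{k\bar l}\,\dv_i-\overline{R^j_{l\bar k}}\,\dv_{\bar j},\label{eq:c1}\\
[\dv_k,\chi]&=\delta_k-(N^i_k+\theta^i_k)\,\dv_i,\label{eq:c2}\\
[\dv_k,\bar\chi]&=-\overline{P^m_{\bar k}}\,\dv_{\bar m},\qquad\text{where } P^m_{\bar k}=\dv_{\bar k}S^m .\label{eq:c3}
\end{align}
The next lemma is standard; we include a proof in our notation.

\begin{lemma}\label{lemma:herm}
For any Finsler metric the matrix $R_{k\bar l}$ is hermitian, and
\[
R_{k\bar l}=-\delta_{\bar l}G_{;k},\qquad
\dv_{\bar j}R_{k\bar l}=G_{i\bar j}R^i_{k\bar l},\qquad
\dv_{j}R_{k\bar l}=G_{j\bar i}\overline{R^i_{l\bar k}} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:basic},
\[
R_{k\bar l}=-\delta_{\bar l}(G_iN^i_k)=-\delta_{\bar l}G_{;k}=-G_{;k\bar l}+G_{i\bar j}N^i_k\overline{N^j_l},
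\]
and the last expression is hermitian. Applying $\dv_{\bar j}$ to $G_iN^i_k=G_{;k}$ we find $G_i\,\dv_{\bar j}N^i_k=0$. Therefore
\[
G_i\,\dv_{\bar j}\delta_{\bar l}N^i_k
=\delta_{\bar l}\big(G_i\,\dv_{\bar j}N^i_k\big)-\big(\dv_{\bar j}\overline{N^m_l}\big)\,G_i\,\dv_{\bar m}N^i_k=0 ,
\]
that is, $G_i\,\dv_{\bar j}R^i_{k\bar l}=0$. This yields the second formula, and the third is its conjugate.
\end{proof}

We set $\sigma_{\bar l}=v^kR_{k\bar l}$. In the weakly K\"ahler case these functions determine the whole matrix $R_{k\bar l}$.

\begin{lemma}\label{lemma:weak}
If $G$ is weakly K\"ahler, then
\begin{equation}\label{eq:EL}
\chi G_k=G_{;k}
\end{equation}
and
\begin{equation}\label{eq:K}
2R_{k\bar l}=\dv_k\sigma_{\bar l}-G_{ki}G^{\bar ji}\,\dv_{\bar j}\sigma_{\bar l}.
\end{equation}
\end{lemma}

\begin{proof}
Applying $\dv_k$ to $\chi G=0$ and using \eqref{eq:c2} and \eqref{eq:basic} we get $\chi G_k=G_{;k}+G_i\theta^i_k$, which is \eqref{eq:EL}. Now we apply $\delta_{\bar l}$ to \eqref{eq:EL}. As $\delta_{\bar l}$ annihilates $v^m$ and $G_k$, eq.~\eqref{eq:c1} and Lemma \ref{lemma:herm} give
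\[
-R_{k\bar l}=v^m[\delta_{\bar l},\delta_m]G_k=G_{ki}\,v^mR^i_{m\bar l}-v^m\dv_kR_{m\bar l}.
\]
It remains to substitute $v^mR^i_{m\bar l}=G^{\bar ji}\dv_{\bar j}\sigma_{\bar l}$ and $v^m\dv_kR_{m\bar l}=\dv_k\sigma_{\bar l}-R_{k\bar l}$.
\end{proof}

\bigskip
\section{Weakly K\"ahler metrics of constant holomorphic curvature}\label{sec:weak}

The bundle $\mathcal T=\pi^\ast T_X$ on $\Tt$ carries the hermitian metric $\langle w,u\rangle=G_{i\bar j}w^i\bar u^j$; norms and adjoints will always refer to this metric. We regard the symmetric matrix $G_{ij}$ as a morphism
\[
\beta\colon\mathcal T\to\mathcal T^\vee,\qquad (\beta w)_i=G_{ij}w^j,
\]
and set $A=\beta^\ast\beta$. This is a nonnegative hermitian endomorphism of $\mathcal T$, which annihilates $v$. In coordinates,
\[
A^i_k=G^{\bar li}H_{k\bar l},\qquad H_{k\bar l}=G_{ki}G^{\bar ji}G_{\bar j\bar l}.
\]
The operator norm $\|\beta\|$ is a continuous function on $\Tt$, of bidegree $(0,0)$. The real Hessian of $G$ along the fibres is the quadratic form $2\big(|w|^2+\operatorname{Re}(G_{ij}w^iw^j)\big)$. Hence it is positive semidefinite exactly where $\|\beta\|\le1$, and positive definite exactly where $\|\beta\|<1$. We shall work on the larger open set
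\[
U=\{v\in\Tt \ :\ \|\beta(v)\|<2\}.
\]

\begin{lemma}\label{lemma:nonempty}
The set $U$ is nonempty. If $G$ is convex, $U=\Tt$.
\end{lemma}

\begin{proof}
Only the first claim needs a proof. Fix a point of $X$ and a positive hermitian form $h$ on its tangent space. Let $m>0$ be the minimum of $G/h$, attained at $v_0$. The function $G-mh$ has a minimum at $v_0$, so the real Hessian of $G$ is positive definite there, and $v_0\in U$.
\end{proof}

In the rest of this section $G$ is weakly K\"ahler, of constant holomorphic curvature $2c$.

\begin{lemma}\label{lemma:sym}
On $U$ one has $\sigma_{\bar l}=cGG_{\bar l}$. In particular, condition \eqref{eq:S} holds on $U$.
\end{lemma}

\begin{proof}
Set $\rho_{\bar l}=\sigma_{\bar l}-cGG_{\bar l}$. Differentiating $\sigma_{\bar l}\bar v^l=cG^2$ we obtain
\[
\bar v^l\dv_k\sigma_{\bar l}=2cGG_k,\qquad \bar v^l\dv_{\bar j}\sigma_{\bar l}=cGG_{\bar j}-\rho_{\bar j}.
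\]
Since $R_{k\bar l}$ is hermitian, $R_{k\bar l}\bar v^l=cGG_k+\overline{\rho_{\bar k}}$. We contract \eqref{eq:K} with $\bar v^l$; as $G_{ki}G^{\bar ji}G_{\bar j}=0$, what is left is
\[
2\,\overline{\rho_{\bar k}}=G_{ki}G^{\bar ji}\rho_{\bar j}.
\]
Taking norms, $2|\rho|\le\|\beta\|\,|\rho|$, so that $\rho=0$ on $U$. Both sides of \eqref{eq:S} are then equal to $cGG_k$.
\end{proof}

\begin{thm}\label{thm:formula}
On $U$ one has
\begin{equation}\label{eq:R}
R_{k\bar l}=\frac c2\,\big(G_kG_{\bar l}+GG_{k\bar l}-GH_{k\bar l}\big).
\end{equation}
Equivalently, with all products computed at $v$,
\begin{equation}\label{eq:B}
B(v,w)=c\left(1+\frac{|\langle w,v\rangle|^2}{|v|^2|w|^2}-\frac{|\beta w|^2}{|w|^2}\right).
\end{equation}
\end{thm}

\begin{proof}
Insert $\sigma_{\bar l}=cGG_{\bar l}$ into \eqref{eq:K}, and use again $G_{ki}G^{\bar ji}G_{\bar j}=0$.
\end{proof}

We record two consequences, which will be needed in the next section. Let $E=v^i\dv_i$, so that $E-\bar E$ acts on functions of bidegree $(p,q)$ as multiplication by $p-q$. Let moreover
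\[
\kappa=-cG ;
\]
by \eqref{eq:basic}, $\chi\kappa=\bar\chi\kappa=0$.

\begin{cor}\label{cor:struct}
On $U$ one has
\begin{equation}\label{eq:chiN}
\bar\chi N^i_k=\frac\kappa2\,(\delta^i_k+A^i_k)-\frac c2\,v^iG_k,\qquad \bar\chi S^i=\kappa v^i,
\end{equation}
and
\begin{equation}\label{eq:bracket}
[\chi,\bar\chi]=\kappa\,(E-\bar E).
\end{equation}
\end{cor}

\begin{proof}
By Lemmas \ref{lemma:herm} and \ref{lemma:sym}, and by \eqref{eq:R},
\[
-G_{i\bar j}\,\bar\chi N^i_k=\bar v^l\dv_{\bar j}R_{k\bar l}=\dv_{\bar j}(cGG_k)-R_{k\bar j}
=\frac c2\,\big(G_kG_{\bar j}+GG_{k\bar j}+GH_{k\bar j}\big).
\]
This is the first formula in \eqref{eq:chiN}. The second follows by contraction with $v^k$, since $\bar\chi v^k=0$. Finally,
\[
[\chi,\bar\chi]=(\bar\chi S^i)\,\dv_i-(\chi\overline{S^j})\,\dv_{\bar j}=\kappa\,(E-\bar E).\qedhere
\]
\end{proof}

\bigskip
\section{Vanishing of the symmetric Hessian for K\"ahler metrics}\label{sec:van}

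Throughout this section $G$ is K\"ahler, of constant holomorphic curvature $2c$. We define derivatives of sections of $\mathcal T$ along $\chi$ and $\bar\chi$ by
\[
(\nabla w)^i=\chi w^i+N^i_kw^k,\qquad (\bar\nabla w)^i=\bar\chi w^i,
\]
and extend them to $\mathcal T^\vee$ and to morphisms by the Leibniz rule. We set
\[
Q=\bar\nabla\beta\colon\mathcal T\to\mathcal T^\vee,\qquad Q_{ij}=\bar\chi G_{ij}.
\]
The matrices of $\beta$ and $Q$ are symmetric, and their entries have bidegree $(-1,1)$ and $(-1,2)$, respectively.

\begin{lemma}\label{lemma:parallel}
One has $\chi\langle w,u\rangle=\langle\nabla w,u\rangle+\langle w,\bar\nabla u\rangle$ for all sections $w,u$ of $\mathcal T$, and $\nabla\beta=0$.
\end{lemma}

\begin{proof}
Since $\theta=0$, eq.~\eqref{eq:c2} reads $[\dv_i,\chi]=\delta_i-N^m_i\dv_m$. Applying $\dv_i$ to $\chi G_{\bar j}=0$ we get $\chi G_{i\bar j}=N^m_iG_{m\bar j}$, which is the first claim. Applying $\dv_j$ to $\chi G_i=G_{;i}$ we get
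\[
\chi G_{ij}+\delta_jG_i-N^m_jG_{im}=G_{j;i}=\delta_iG_j+N^m_iG_{mj},
\]
so that
\[
(\nabla\beta)_{ij}=\chi G_{ij}-N^m_iG_{mj}-N^m_jG_{im}=\delta_iG_j-\delta_jG_i .
\]
The left-hand side is symmetric in $i,j$ and the right-hand side is skew-symmetric. Hence both vanish.
\end{proof}

By the first claim, $\nabla(L^\ast)=(\bar\nabla L)^\ast$ and $\bar\nabla(L^\ast)=(\nabla L)^\ast$ for every morphism $L$.

\begin{lemma}\label{lemma:Q}
On $U$ the following identities hold:
\begin{enumerate}
\item[(i)] $Q^\ast Q=\kappa\,\beta^\ast\beta$ and $QQ^\ast=\kappa\,\beta\beta^\ast$;
\item[(ii)] $\nabla Q=-\kappa\,\beta\,(\id-A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We apply $\dv_j$ to $\bar\chi G_i=0$. By \eqref{eq:c3},
\begin{equation}\label{eq:QP}
Q_{ij}=G_{i\bar m}\overline{P^m_{\bar j}}.
\end{equation}
Next we apply $\dv_k$ to $\bar\chi S^i=\kappa v^i$. By \eqref{eq:c3} and the K\"ahler condition $\dv_kS^i=2N^i_k$,
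\[
2\,\bar\chi N^i_k-P^i_{\bar m}\overline{P^m_{\bar k}}=\kappa\,\delta^i_k-c\,v^iG_k .
\]
Comparing with \eqref{eq:chiN} we find $P^i_{\bar m}\overline{P^m_{\bar k}}=\kappa A^i_k$.

After a linear change of coordinates we may assume that $G_{i\bar j}$ is the identity matrix at the given point of $U$. There $P=\bar Q$ by \eqref{eq:QP}, and the last identity becomes $\bar QQ=\kappa\,\bar\beta\beta$. As the matrices $Q$ and $\beta$ are symmetric, this is the first equation in (i), and its conjugate is the second.

(ii) In matrix notation $\nabla\beta=0$ reads $\chi\beta=N^t\beta+\beta N$. Since $\beta v=0$, eq.~\eqref{eq:chiN} gives $\beta\,(\bar\chi N)=\frac\kappa2\,\beta(\id+A)$. This matrix is symmetric, for in a unitary frame $\beta A=\beta\bar\beta\beta$. Therefore
\[
\bar\chi\chi\beta=N^tQ+QN+\kappa\,\beta(\id+A).
\]
On the other hand $[\chi,\bar\chi]\beta=-2\kappa\beta$ by \eqref{eq:bracket}. Adding the two equations,
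\[
\nabla Q=\chi\bar\chi\beta-N^tQ-QN=\kappa\,\beta(A-\id).\qedhere
\]
\end{proof}

When $c>0$ the two sides of (i) have opposite signs, and this is enough to conclude. When $c<0$ the same equation says that $Q$ and $\beta$ differ, up to a scalar, by a unitary operator. We shall show that the determinant of this operator violates the commutation rule \eqref{eq:bracket}.

\begin{prop}\label{prop:van}
If $c\ne0$, then $\beta=0$ on $U$.
\end{prop}

\begin{proof}
If $c>0$ we have $\kappa<0$, and the trace of the first equation in Lemma \ref{lemma:Q}(i) gives $\beta=0$.

Let $c<0$, so that $\kappa>0$. Suppose that the maximal rank $r$ of $\beta$ on $U$ is positive, and restrict to the set where the rank is $r$, which is open and $\Com^\ast$-invariant. Here $\mathcal K=\ker\beta$ is a smooth subbundle of $\mathcal T$, and $\ker Q=\mathcal K$ by Lemma \ref{lemma:Q}(i). If $w$ is a section of $\mathcal K$, differentiating $\beta w=0$ we get
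\[
\beta(\nabla w)=-(\nabla\beta)w=0,\qquad \beta(\bar\nabla w)=-Qw=0 .
\]
So $\mathcal K$ is preserved by $\nabla$ and $\bar\nabla$. By Lemma \ref{lemma:parallel} the same is true for the rank $r$ bundle $\mathcal V=\mathcal K^\perp$, which is also preserved by $A$. From now on all endomorphisms and traces are taken on $\mathcal V$.

Being symmetric with kernel $\mathcal K$, both $\beta$ and $Q$ map $\mathcal V$ isomorphically onto the annihilator of $\mathcal K$. There is thus a unique automorphism $W$ of $\mathcal V$ such that
\[
Q=\beta W .
\]
Since $\nabla\beta=0$, Lemma \ref{lemma:Q} translates into
\begin{equation}\label{eq:W1}
WW^\ast=\kappa\id,\qquad \nabla W=-\kappa\,(\id-A).
\end{equation}
Taking adjoints, $\bar\nabla W^\ast=-\kappa(\id-A)$. We apply $\bar\nabla$ to the first equation in \eqref{eq:W1}, obtaining $(\bar\nabla W)W^\ast=\kappa\,W(\id-A)$, and multiply on the right by $W/\kappa$. The result is
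\begin{equation}\label{eq:W2}
\bar\nabla W=W(\id-A)W .
\end{equation}

Let $\tau$ be a local branch of $\log\det W$, and let $f=\tr\big((\id-A)W\big)$. As $W^{-1}=W^\ast/\kappa$, eqs.~\eqref{eq:W1} and \eqref{eq:W2} give
\[
\bar\chi\tau=\tr(W^{-1}\bar\nabla W)=f,\qquad
\chi\tau=\tr(W^{-1}\nabla W)=-\bar f .
\]
Moreover $\nabla A=\nabla(\beta^\ast\beta)=Q^\ast\beta$, whence $(\nabla A)W=Q^\ast Q=\kappa A$. It follows that
\[
\chi f=\tr\big(-(\nabla A)W+(\id-A)\nabla W\big)=-\kappa\,\tr\big(A+(\id-A)^2\big).
\]
This quantity is real, and therefore
\begin{equation}\label{eq:first}
[\chi,\bar\chi]\,\tau=\chi f+\bar\chi\bar f=-2\kappa\,\tr\big(\id-A+A^2\big).
\end{equation}

Now we compute the same bracket by homogeneity. The subspace $\mathcal V$ does not change when $v$ is replaced by $\lambda v$, while $W$ gets multiplied by $\bar\lambda$. So $\det W$ has bidegree $(0,r)$, and by \eqref{eq:bracket}
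\begin{equation}\label{eq:second}
[\chi,\bar\chi]\,\tau=-r\kappa .
\end{equation}
Let $a_1,\dots,a_r$ be the eigenvalues of $A$ on $\mathcal V$, which are real. Comparing \eqref{eq:first} with \eqref{eq:second} we obtain
\[
0=\sum_{i=1}^r(1-2a_i+2a_i^2)=\sum_{i=1}^r\big(a_i^2+(1-a_i)^2\big),
\]
which is impossible for $r>0$.
\end{proof}

\bigskip
\section{Classification of K\"ahler-Finsler space forms}\label{sec:class}

We can now prove the main result.

\begin{thm}\label{thm:main}
A K\"ahler-Finsler metric of constant nonzero holomorphic curvature is hermitian. Hence it is locally holomorphically isometric to a multiple of the Fubini-Study metric of $\mathbb P^n$, or of the Bergman metric of the ball.
\end{thm}

\begin{proof}
By Proposition \ref{prop:van}, the open set $U=\{\|\beta\|<2\}$ coincides with the closed set $\{\beta=0\}$. It is nonempty by Lemma \ref{lemma:nonempty}, and $\Tt$ is connected. So $G_{ij}=0$ on all of $\Tt$. Then
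\[
\dv_kG_{i\bar j}=\dv_{\bar j}G_{ik}=0,\qquad \dv_{\bar k}G_{i\bar j}=\dv_i\overline{G_{jk}}=0,
\]
so that $G_{i\bar j}$ does not depend on $v$. Thus $G$ is an ordinary K\"ahler metric of constant holomorphic sectional curvature, and the second claim is classical \cite[\S IX.7]{KN}.
\end{proof}

The hypothesis that the curvature is nonzero cannot be dropped: any translation invariant Finsler metric on $\Com^n$ is K\"ahler and flat. Such a metric is called a {\em Minkowski metric}. The next result shows that in the convex case there are locally no other examples; under condition \eqref{eq:S} the flat case was treated in \cite{AP3}.

\begin{prop}\label{prop:flat}
A convex K\"ahler-Finsler metric with vanishing holomorphic curvature is locally holomorphically isometric to a Minkowski metric.
\end{prop}

\begin{proof}
Here $U=\Tt$ and $\kappa=0$. By Lemma \ref{lemma:Q}(i) and \eqref{eq:QP} we have $\dv_{\bar m}S^i=0$. The functions $S^i$ are then holomorphic and homogeneous of degree $2$ in $v$, hence quadratic, and
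\[
N^i_k=\tfrac12\,\dv_kS^i=\Gamma^i_{jk}(z)\,v^j
\]
for a torsion-free linear connection $\Gamma$ on $T_X$. By \eqref{eq:R} and Lemma \ref{lemma:herm}, $R^i_{k\bar l}=0$, so $\Gamma$ is holomorphic. The bracket $[\delta_k,\delta_l]$ is a combination of the $\dv_i$ which annihilates every $G_{\bar j}$, and is therefore zero. This means that $\Gamma$ is flat. In affine coordinates for $\Gamma$ we have $N^i_k=0$, whence $G_{;k}=G_iN^i_k=0$.
\end{proof}

\begin{cor}\label{cor:class}
Let $X$ be simply connected, with a complete K\"ahler-Finsler metric $G$ of constant holomorphic curvature $2c$. Up to holomorphic isometry:
\begin{enumerate}
\item[(i)] if $c>0$, $X$ is $\mathbb P^n$ with a multiple of the Fubini-Study metric;
\item[(ii)] if $c<0$, $X$ is the ball with a multiple of the Bergman metric;
\item[(iii)] if $c=0$ and $G$ is convex, $X$ is $\Com^n$ with a Minkowski metric.
\end{enumerate}
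\end{cor}

\begin{proof}
The first two cases follow from Theorem \ref{thm:main} and the classification of complete simply connected K\"ahler space forms, due to Hawley and Igusa \cite[\S IX.7]{KN}. In the third case the flat connection $\Gamma$ has a global parallel frame, in which $G$ is independent of the point. The hermitian metric that makes this frame unitary is K\"ahler, flat, and uniformly equivalent to $G$, hence complete. The same classification identifies $X$ with $\Com^n$, and the frame with a constant one.
\end{proof}

\bigskip
\section{The Kobayashi metric of strongly convex domains}\label{sec:Kob}

In this section $D\subset\Com^n$ is a bounded strongly convex domain with $C^\infty$ boundary, and $G$ is the square of its Kobayashi metric.

\begin{thm}
The holomorphic bisectional curvature of the Kobayashi metric of $D$ is
\[
B(v,w)=-2\left(1+\frac{|\langle w,v\rangle|^2}{|v|^2|w|^2}-\frac{|\beta w|^2}{|w|^2}\right).
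\]
In particular,
\[
-4\le B(v,w)\le-2\big(1-\|\beta(v)\|^2\big)<0 .
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:Lempert}, $G$ is weakly K\"ahler with $c=-2$, and $\|\beta\|<1$ everywhere. So \eqref{eq:B} holds on all of $\Tt$.
\end{proof}

For the last result we need one more fact from \cite{Le1}. Let $\Delta$ be the unit disc, and fix $p\in D$. For every $v\in T_pD$ with $G(v)=1$ there is a unique holomorphic map $f_v\colon\Delta\to D$, with $f_v(0)=p$ and $f_v'(0)=v$, which is an isometry for the Kobayashi distances. Moreover, the formula $\Psi(\zeta v)=f_v(\zeta)$ defines a homeomorphism $\Psi$ of the indicatrix $\{G<1\}\subset T_pD$ onto $D$.

\begin{thm}
If the Kobayashi metric of $D$ is K\"ahler over a nonempty open subset of $D$, then $D$ is biholomorphic to the ball.
\end{thm}

\begin{proof}
Let $p$ be a point of that subset. By Theorem \ref{thm:main}, near $p$ the metric is hermitian and K\"ahler, of holomorphic curvature $-4$. Thus the indicatrix at $p$ is a Euclidean ball $\mathbb B$. If we equip $\mathbb B$ with its own Kobayashi metric, there is a holomorphic isometry $\Phi$ from a neighbourhood of $0\in\mathbb B$ onto a neighbourhood of $p$, whose differential at $0$ is the identity.

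For a unit vector $v$ and small real $t$, the curves $\Phi(v\tanh t)$ and $f_v(\tanh t)$ are unit speed geodesics of a Riemannian metric, with the same initial vector. So they coincide, and by the identity principle $\Phi(\zeta v)=f_v(\zeta)$ for small $\zeta\in\Com$.

Let $\Phi=\sum_m\Phi_m$ be the expansion of $\Phi$ into homogeneous polynomials. Then $\Phi_m(v)$ is the $m$-th Taylor coefficient of $f_v$. As $D$ is bounded, the Cauchy estimates bound $\Phi_m(v)$ uniformly in $m$ and in the unit vector $v$. The series therefore converges locally uniformly on $\mathbb B$, and its sum is $\Psi$. So $\Psi$ is a holomorphic bijection of $\mathbb B$ onto $D$.
\end{proof}

In particular, the Kobayashi metric of any such domain which is not biholomorphic to the ball is weakly K\"ahler, but is not K\"ahler over any nonempty open subset.

Finally, Abate and Patrizio proved that a complete weakly K\"ahler Finsler metric of constant holomorphic curvature $-4$ which satisfies \eqref{eq:S} is the Kobayashi metric of the underlying manifold \cite{AP1,AP2}. By Lemmas \ref{lemma:nonempty} and \ref{lemma:sym}, for convex metrics the hypothesis \eqref{eq:S} may be dropped from their theorem.

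\end{document}
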